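\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\def\R{\mathbb R}
\def\ep{\varepsilon}
\def\F{\mathcal F}
\def\HH{\mathcal H}
\def\RR{\mathcal R}
\def\OO{\mathcal O}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Non homogeneous blow-ups for the $p$-Laplacian]
{A minimizer of the one phase problem for the $p$-Laplacian with no homogeneous blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimizers of
$$J_p(v)=\int |\nabla v|^p+(p-1)\chi_{\{v>0\}}.$$
When $p=2$, the monotonicity formula of Weiss shows that every blow-up at a free boundary point is homogeneous. We prove that this theorem does not extend to the $p$-Laplacian. For an unbounded set of exponents $p$, and in high dimension, we construct a global minimizer with an isolated singularity whose rescalings rotate at constant speed with respect to the logarithm of the scale. Its blow-ups form a circle, and none of them is homogeneous. Thus, for these exponents, no monotonicity formula of any form can single out the homogeneous minimizers. The example is also a limit of solutions of the singular perturbation problem of combustion theory.
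\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the singular points of the one phase problem
\begin{equation}\label{fbp}
\begin{cases}
\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u)=0&\text{in }\{u>0\},\\
|\nabla u|=1&\text{on }\partial\{u>0\},
\end{cases}
\end{equation}
which is the Euler--Lagrange equation of
$$J_p(v;B)=\int_B|\nabla v|^p+(p-1)\chi_{\{v>0\}}\,dy,\qquad B\subset\R^N.$$
Let $u\ge0$ be a minimizer with $0\in\partial\{u>0\}$. The rescalings $u_\tau(y)=u(\tau y)/\tau$ are uniformly Lipschitz, and their limits along sequences $\tau\to0$ are the \emph{blow-ups} of $u$. We ask whether blow-ups must be homogeneous of degree one.

Problem \eqref{fbp} is the high activation energy limit of a model of flame propagation. The passage to the limit was studied for the $p$-Laplacian by Danielli, Petrosyan and Shahgholian \cite{DPS}. Mart\'{\i}nez and Wolanski \cite{MW2} treated operators with Lieberman's growth condition, and proved that the reduced free boundary of a nondegenerate limit is $C^{1,\alpha}$. For minimizers, the same regularity holds outside a set of zero $(N-1)$-dimensional measure \cite{AC,DP,MW1}. These results do not describe the remaining points.

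For the Laplacian those points are now well understood, and the theory starts from the monotonicity formula of Weiss \cite{W}, by which all blow-ups are homogeneous. Dimension reduction and the study of cones \cite{CJK,JS,O,DJ} then give the sharp bound $N-7$ for the dimension of the singular set. Moreover, a blow-up with an isolated singularity is unique \cite{ESV}.

For $p\ne2$ no substitute for Weiss' formula has been found. Karakhanyan \cite{K} obtained one for quasilinear energies under additional structural hypotheses. De Rosa, Neumayer and Yu \cite{DNY} proved without any monotonicity that, for every $p$, the singular set has codimension greater than two. They also showed, for uniformly convex integrands, that formulas of Weiss' form (scaled energy minus a boundary integral) do not hold in general. This leaves open whether some other quantity is monotone for $J_p$, and whether its blow-ups are homogeneous.

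We answer both questions in the negative. Let $\OO_\vartheta$ be the rotation of angle $\vartheta$ in the first two coordinates of $\R^N$.

\begin{teo}\label{main}
There is an unbounded set $\mathcal P\subset(2,\infty)$ with the following property. Let $p_0\in\mathcal P$, $\eta>0$ and $N\ge N_0(p_0,\eta)$. Then there exist $p\in(p_0-\eta,p_0+\eta)$, $\omega>0$ and a Lipschitz function $u:\R^N\to[0,\infty)$ such that:
\begin{enumerate}
\item $0\in\partial\{u>0\}$, and outside the origin the free boundary is smooth and $u$ is a classical solution of \eqref{fbp};
\item in every ball, $u$ is the only minimizer of $J_p$ with its boundary values;
\item $u_\tau=u\circ\OO_{\omega\log\tau}$ for all $\tau>0$, and the functions $u\circ\OO_\vartheta$, $0\le\vartheta<2\pi$, are pairwise distinct.
\end{enumerate}
In particular, the blow-ups of $u$ at the origin are the functions $u\circ\OO_\vartheta$, and none of them is homogeneous.
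\end{teo}

Since $u_\tau$ is periodic in $\log\tau$, we obtain an obstruction that assumes nothing on the form of the monotone quantity, not even continuity.

\begin{corol}\label{nomono}
Let $p,N$ be as in Theorem \ref{main}. There is no real function $\mathcal W$, defined on the global minimizers $v$ of $J_p$ with $0\in\partial\{v>0\}$, such that $\tau\mapsto\mathcal W(v_\tau)$ is always monotone, and is constant only when $v$ is homogeneous.
\end{corol}

The example belongs to the class of limits studied in \cite{DPS,MW2}. Let $\beta$ be Lipschitz, positive in $(0,1)$ and zero elsewhere, with $\int\beta=(p-1)/p$, and let $\beta_\eta(s)=\beta(s/\eta)/\eta$.

\begin{corol}\label{combustion}
In every ball, the function $u$ of Theorem \ref{main} is the locally uniform limit, as $\eta\to0$, of energy minimizing solutions of $\Delta_pu^\eta=\beta_\eta(u^\eta)$.
\end{corol}

\begin{remark}
Adding dummy variables gives examples with the same $p$ in all higher dimensions. Our exponents are located by a bifurcation argument, and $N_0$ is not explicit. We make no claim about a prescribed $p\ne2$, or about low dimensions.
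\end{remark}

The integrand of $J_p$ cannot be adapted to a given candidate, so the spiral has to be produced by the equation. We obtain it by a Hopf bifurcation, with $\log|y|$ as time and $p$ as parameter. We first construct, in high dimension, a cone whose positivity set is a thin tube around the cone over a product of three spheres. Its cross section is close to the radial solution of a planar problem. For suitable large $p$, this cone has a pair of Jacobi fields whose degrees cross the line $\re=1$. The main point is that these degrees are \emph{not real}, which is impossible for $p=2$. Their imaginary part appears at second order in the width of the tube, and we express it as $(p-2)$ times the integral of a function of constant sign.

Several tools come from elsewhere. The planar problem is the self-similar form of a parabolic one, and viewing parabolic equations as elliptic equations in high dimension is an idea of Perelman \cite{P}; see also \cite{D}. We fix the free boundary by a Legendre transform, in the tradition of \cite{KN}. The bifurcation argument is the usual one for rotating waves \cite{GS}, with a degree in place of transversality. Our criterion for minimality is in the spirit of Lawlor's curvature criterion \cite{L}.

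\subsection*{Outline of the paper}
Section 3 contains the spectral analysis of the planar problem. In Section 4 we construct the cones (Proposition \ref{cone}). In Section 5 we prove that the critical degrees are not real (Proposition \ref{complex}), and that a second, almost neutral, pair of Jacobi fields causes no resonance (Proposition \ref{hyper}). Section 6 gives the criterion for minimality, and Section 7 the proofs of the results above. The Appendix contains a lemma on linear equations in the plane.

\section{Notation}

Throughout, $p>2$ and $\delta=1/(p-1)\in(0,1)$. For matrices, $A:B=\tr(AB)$. In the plane, $D$ is the unit disc, $\theta$ is the polar angle, and
$$\nu=(\cos\theta,\sin\theta),\qquad a_0=\delta I+(1-\delta)\nu\otimes\nu .$$
We write $\Theta$ for the rotation of angle $2\pi/3$, and \emph{the reflection} is $\theta\mapsto-\theta$. A radial function times $e^{ij\theta}$ has \emph{mode} $j$. An operator has mode $j$ if it adds $j$ to the mode of a function. We set
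$$\HH=\{\phi\in W^{2,2}(D;\mathbb C):\ q\cdot\nabla\phi(q)=\phi(q)\text{ on }\partial D\}.$$

We split $n=N-3$ as $n_1+n_2+n_3$ with $n_1=n_2$, and write $y=(y^1,y^2,y^3)$ with $y^i\in\R^{n_i+1}$ and $s_i=|y^i|$. Let
$$\ep=(\delta n)^{-1/2},\quad \mu_i=\frac{n_i}n,\quad h=\Big(\frac{n_3}{2n_1}\Big)^{1/2},\quad
v_{1},v_2=\big(h,\pm\sqrt{1+h^2}\big),\quad v_3=\Big(-\frac1h,0\Big).$$
Then $\sum\mu_iv_i=0$ and $\sum\mu_iv_i\otimes v_i=I$. The trilinear form $T=\sum\mu_iv_i\otimes v_i\otimes v_i$ satisfies
\begin{equation}\label{T}
T(\theta):=T(\nu,\nu,\nu)=T_1\cos\theta+T_3\cos3\theta,\quad
T_1=\frac34\Big(2h-\frac1h\Big),\quad T_3=-\frac14\Big(2h+\frac1h\Big).
\end{equation}
We call $T^{(1)}$ the symmetric trilinear form with $T^{(1)}(\nu,\nu,\nu)=T_1\cos\theta$. Thus $T-T^{(1)}$ is invariant under $\Theta$.

Limits as $\ep\to0$ are taken along sequences $n\to\infty$ on which $\delta$ and $h$ converge, in $(0,1)$ and $(0,\infty)$ respectively. When an object of Section 3 appears in a formula containing $\ep$, it is taken at the current value of $\delta$.

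\section{The limit problem in the plane}

Let $r=|x|$, $x\in\R^2$, and let $U_0=\sum c_ir^{2i}$, $c_0>0$, solve
$$U_0''+\Big(\frac\delta r-2r\Big)U_0'+U_0=0,\qquad\text{so that}\qquad c_{i+1}=\frac{(4i-1)\,c_i}{(2i+2)(2i+1+\delta)}.$$
All the $c_i$ with $i\ge1$ are negative. Hence $U_0$ is uniformly concave and has one positive zero $R$. We put $t(r)=-U_0'(r)$ and fix $c_0$ by $t(R)=1$. The map $x\mapsto q=t(r)\nu$ is an analytic diffeomorphism of $\overline B_R$ onto $\overline D$, and we use it to regard $r$ as a function on $D$. Primes denote derivatives in $r$, while gradients of functions on $D$ are taken in $q$. The Legendre transform $W_0=U_0+rt$ is uniformly convex in $D$, and $\nabla W_0=r\nu$. These objects are analytic in $\delta$, also at $\delta=0$.

Let
$$L=\partial_r^2+\Big(\frac\delta r-2r\Big)\partial_r+\frac{\delta}{r^2}\partial_\theta^2,\qquad
\langle f,g\rangle=\int_0^{2\pi}\!\!\int_0^Rf\bar g\,w\,dr\,d\theta,\qquad w=r^\delta e^{-r^2}.$$
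The operator $L=a_0:D_x^2-2x\cdot\nabla_x$ is uniformly elliptic with bounded coefficients, and the boundary condition in $\HH$ reads $(\phi/t)'(R)=0$. Since $r^{\delta-1}\in L^2(D)$, the pairing is defined for $f\in L^2(D)$ and $g$ bounded. Integration by parts shows that $L$ is symmetric on $\HH$.

We call $\gamma$ an \emph{eigenvalue} if $L+\gamma$ has a nontrivial kernel in $\HH$. In mode $j\ge0$, the solutions of $(L+\gamma)\phi=0$ that are $W^{2,2}$ near the origin are the multiples of the \emph{regular solution} $r^{\alpha_j}(1+O(r^2))$ given by the method of Frobenius. Here $\alpha_0=0$ and, for $j\ge1$, $\alpha_j\ge1$ solves $\alpha_j(\alpha_j-1+\delta)=\delta j^2$. Let $\gamma_j$ be the first eigenvalue of this Sturm--Liouville problem and $\phi_j(r)>0$ its eigenfunction.

\begin{lema}\label{spec}
If $\gamma\le1$ and $(j,\gamma)\ne(0,1)$, the regular solution is positive in $(0,R]$. Every eigenvalue $\gamma\le1$ is one of the $\gamma_j$, with eigenspace spanned by $\phi_je^{\pm ij\theta}$. Moreover, $\phi_1=t$ and
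$$-3<\gamma_0<\gamma_1=-1<\gamma_2<\gamma_3<\cdots$$
\end{lema}

\begin{proof}
The regular solution satisfies $\big(w(\phi'U_0-\phi U_0')\big)'=w\,(1-\gamma+\delta j^2r^{-2})\,\phi\, U_0$. This gives the first assertion. The second follows, because only first eigenfunctions are positive and $U_0\notin\HH$.

Differentiating the equation of $U_0$ we get $L(te^{i\theta})=te^{i\theta}$, so $\gamma_1=-1$. The $\gamma_j$ increase strictly by the Rayleigh principle. Finally, $\psi=U_0+2rt$ is positive, $L\psi=3\psi$ and $(\psi/t)'(R)=1$. Green's formula gives $(3+\gamma_0)\int\phi_0\psi w\,dr=w(R)\phi_0(R)>0$.
\end{proof}

The next lemma selects the exponents.

\begin{lema}\label{choice}
There are arbitrarily large integers $\ell$, not divisible by $3$, and numbers $\delta_\ell\to0$, such that $\gamma_\ell$, as a function of $\delta$, has a simple zero at $\delta_\ell$, and $1$ is not an eigenvalue for $\delta=\delta_\ell$.
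\end{lema}

\begin{proof}
Replace $\delta j^2$ by a parameter $E>0$ and call $\gamma(\delta,E)$ the first eigenvalue. It is a simple zero of the function obtained by inserting the Frobenius series in the boundary condition. So it is analytic in $(\delta,E)$, also at $\delta=0$. The derivative $\partial_E\gamma$ is the mean of $r^{-2}$ with respect to $\phi^2w\,dr$, and therefore $\partial_E\gamma>R^{-2}$.

For $\delta=0$ the function $f=te^{-r^2/2}$ satisfies $f''=r^2f$ and $f(0)=0$, so $f/r$ is increasing. Using $t$ in the Rayleigh quotient, and then Chebyshev's integral inequality,
$$\gamma(0,E)\le-1+E\,\frac{\int_0^R(f/r)^2\,dr}{\int_0^Rr^2(f/r)^2\,dr}\le-1+\frac{3E}{R^2}.$$
Hence the equations $\gamma(\delta,E_i)=i$, $i=0,1$, define analytic functions $E_i(\delta)$ near $\delta=0$, with $E_0(0)\ge R^2/3$ and $0<E_1(0)-E_0(0)<R^2$. It follows that $\varrho=(E_1(0)/E_0(0))^{1/2}$ lies in $(1,2)$.

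For large $\ell$, the equation $\delta\ell^2=E_0(\delta)$ has a simple root $\delta_\ell=O(\ell^{-2})$. At this root, $1$ is an eigenvalue only if
$$\ell\,\big(E_1(\delta_\ell)/E_0(\delta_\ell)\big)^{1/2}=\ell\varrho+O(1/\ell)$$
is an integer. For large $i$ this cannot happen for both $\ell=3i+1$ and $\ell=3i+2$.
\end{proof}

From now on $\ell\ge4$ is as in Lemma \ref{choice}, and $\delta$ lies in a small closed interval $\mathcal I$ centered at $\delta_\ell$. On $\mathcal I$, the number $1$ is not an eigenvalue, $\gamma_\ell<1$, and $\gamma_\ell$ vanishes only at $\delta_\ell$. We define radial functions $\xi$ and $z_\pm$ by solving in $\HH$
\begin{equation}\label{xiz}
(L+1)(t\xi e^{i\theta})=r^2te^{i\theta},\qquad
(L+\gamma_\ell)\big(\phi_\ell z_\pm e^{i(\ell\pm1)\theta}\big)=r\phi_\ell e^{i(\ell\pm1)\theta}.
\end{equation}
Observe that $\xi$ is an even power series in $r$.

\begin{lema}\label{signs}
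In $(0,R)$ we have $\xi'<0$ and $z_-'<z_+'$.
\end{lema}

\begin{proof}
Let $z$ be one of the three functions. Put $\varpi=t^2w$ for $\xi$, $\varpi=\phi_\ell^2w$ for $z_\pm$, and $J=\varpi z'$. Then
$$J'=\varpi(f-cz),\qquad J(0)=J(R)=0.$$
Here $(f,c)=(r^2,2)$ for $\xi$, and $(f,c)=(r,c_\pm r^{-2})$ for $z_\pm$, with $c_\pm=\delta(\ell^2-(\ell\pm1)^2)$.

For $\xi$ and $z_-$ we have $c>0$ and $(f/c)'>0$. By Lemma \ref{spec}, the regular solution of the homogeneous equation gives a function $z^0>0$ in $(0,R]$, and $J^0=-\varpi(z^0)'=\int_0^r\varpi cz^0$ is positive. The function
$$\frac{J'J^0-J(J^0)'}{\varpi c}=\Big(\frac fc-z\Big)J^0-Jz^0$$
vanishes at $r=0$, by the Frobenius expansions, and has derivative $(f/c)'J^0>0$. So $J/J^0$ is strictly increasing. It vanishes at $R$, and thus $J<0$ in $(0,R)$.

Next, $(r^2J_\pm'/\varpi)'+c_\pm J_\pm/\varpi=3r^2$. Hence $d=J_+-J_-$ vanishes at both ends and satisfies
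$$(r^2d'/\varpi)'+c_+d/\varpi=(c_--c_+)J_-/\varpi<0.$$
Since $c_+<0$, the maximum principle gives $d>0$.
\end{proof}

\section{A family of cones}

We look for homogeneous solutions that depend only on $s=(s_1,s_2,s_3)$. For such functions, where $\nabla u\ne0$, the equation $\Delta_pu=0$ is
\begin{equation}\label{red}
\delta\Delta_su+(1-\delta)\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2}+\frac1{\ep^2}\sum_i\frac{\mu_i}{s_i}\,u_{s_i}=0.
\end{equation}
We introduce $\rho>0$ and $x\in\R^2$ by $s_i=\sqrt{\mu_i}\,\rho\,(1+\ep\,v_i\cdot x)$, so that $(\rho,\ep\rho x)$ are orthonormal coordinates in $\R^3$. We take $u=\ep\rho\,U(x)$ with $U$ concave, and pass to the Legendre transform
$$q=-\nabla U(x),\qquad W(q)=U+q\cdot x,\qquad x=\nabla W,\qquad H:=(D^2W)^{-1}=-D^2U .$$
Then $\nabla u=(\ep W,-q)$. Setting $G=|q|^2+\ep^2W^2$ and $\zeta=q+\ep^2Wx$, equation \eqref{red} multiplied by $\ep\rho$ becomes
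\begin{equation}\label{F}
\F(W):=b-a:H=0,
\end{equation}
where
\begin{align*}
a&=\delta\,(I+\ep^2x\otimes x)+(1-\delta)\frac{\zeta\otimes\zeta}{G},\\
b&=\sum_i\mu_i\frac{W+(v_i\cdot x)(v_i\cdot q)}{1+\ep\,v_i\cdot x}=W+x\cdot q-\ep\,T(x,x,q)+O(\ep^2).
\end{align*}
The free boundary conditions are
\begin{equation}\label{bc}
q\cdot\nabla W=W,\qquad G=\text{constant}.
\end{equation}
The value of the constant is irrelevant, since we may multiply $u$ by a number.

Let $\F_0(W)=W+q\cdot\nabla W-a_0:H$ be the operator for $\ep=0$. Then $\F_0(W_0)=0$ and $\F_0'(W_0)=L+1$. The convergence $a\to a_0$ is not uniform near $q=0$, and this is the reason for working in Sobolev spaces. We define $W_1\in\HH$, and its part $V$ of modes $\pm1$, by
$$(L+1)W_1=r^2t\,T(\theta),\qquad V=T_1\,t\,\xi\cos\theta .$$
The function $V$ is smooth and odd, and $W_1-V$ has modes $\pm3$.

\begin{prop}\label{cone}
Let $\delta\in\mathcal I$, let $h$ vary in a compact subset of $(0,\infty)$, and let $n$ be large. Then \eqref{F}, \eqref{bc} has a smooth solution $W$, which is invariant under the reflection, depends analytically on $\delta$, and satisfies $C^{-1}I\le D^2W\le CI$. Its domain is the image of $D$ under a diffeomorphism that preserves rays, is the identity in $\{|q|\le1/2\}$, and is $O(\ep^3)$-close to the identity in every $C^i$. Identifying the domain with $D$, we have:
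\begin{enumerate}
\item $(W-W_0)/\ep$ is bounded in $W^{2,2}(D)\cap C^1(\overline D)$, and converges to $W_1$ smoothly away from the origin.
\item $(W-\ep V)-(W-\ep V)\circ\Theta=\ep^2Z_\ep$, where $Z_\ep$ is bounded in $W^{2,2}(D)\cap C^1(\overline D)$ and $\ep D^2Z_\ep\to0$ uniformly. Every weak limit of $Z_\ep$ has only modes $|j|\le6$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1.} \emph{An approximate solution.} Let $\tau(\varrho)$ be the smooth odd solution of
$$\Big(1-\frac{1-\delta}{1+\tau^2}\Big)\frac{d\tau}{d\varrho}+\delta\,\frac\tau\varrho=1+\delta .$$
Comparison with linear functions gives $\varrho\le\tau\le\frac{1+\delta}{2\delta}\varrho$ for $\varrho>0$. So $\tau$ is global, and its derivative lies between two positive constants. Moreover $\frac d{d\varrho}\big(\varrho^\delta(\tau-\varrho)\big)=O(\varrho^{\delta-2})$, so $\tau-\varrho=O(\varrho^{-\delta})$ at infinity, and the equation gives the corresponding bounds for the derivatives.

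Let $K$ be the radial function with $K(0)=0$ whose radial derivative at $|z|=c_0\tau$ is $(1+\delta)(\varrho(\tau)-\tau)$. It is smooth and $|D^iK(z)|\le C_i(1+|z|)^{1-\delta-i}$. Since $D^2W_0(0)=\frac{1+\delta}{c_0}I$, the matrix $D^2W_0(0)+D^2K$ is uniformly positive, and the equation for $\tau$ says that
\begin{equation}\label{inner}
\Big(\delta I+\frac{(1-\delta)\,q\otimes q}{|q|^2+\ep^2c_0^2}\Big):\big(D^2W_0(0)+D^2K(q/\ep)\big)^{-1}=c_0=a_0:\big(D^2W_0(0)\big)^{-1}.
\end{equation}
Put $\overline W=W_0+\ep^2\chi K(q/\ep)$, where $\chi$ is a radial cutoff equal to $1$ near $0$ and supported in $\{|q|<1/2\}$. Then $\overline W$ is uniformly convex and $|D^3\overline W|\le C/\ep$. Also, $(\overline W-W_0)/\ep$ is bounded in $W^{2,2}\cap C^1$ and tends to $0$ smoothly away from the origin.

If we replace $D^2W_0(0)$ by $D^2W_0(q)$ in \eqref{inner}, the two ends differ by at most $Ct^2(1+t/\ep)^{-1-\delta}$. The other terms of $\F(\overline W)-\F_0(W_0)$ are $O(\ep)$. Thus $|\F(\overline W)|\le C\ep$, and in the same way $|\nabla\F(\overline W)|\le C$.

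\medskip
{\bf Step 2.} \emph{The exact solution.} We look for the graph of $W$ in the form
$$\big\{(\Lambda q,\widehat W(q)):q\in D\big\},\qquad \widehat W=\overline W+Z,\qquad \Lambda^2=1-\ep^2\chi_1\,(\widehat W^2-W_0^2).$$
Here $\chi_1$ is a radial cutoff equal to $1$ near $\partial D$ and supported in $\{|q|>1/2\}$. The second condition in \eqref{bc} then holds automatically, and the other equations become
\begin{equation}\label{fixed}
\F(\overline W+Z)=\ep^2G_1\ \text{ in }D,\qquad q\cdot\nabla Z-Z=\ep^2G_2\ \text{ on }\partial D.
\end{equation}
The functions $G_1(q,Z,\nabla Z,D^2Z)$ and $G_2(q,Z,\nabla Z)$ are uniformly smooth and vanish for $Z\equiv0$.

Let $\sigma>2$ be given by Lemma \ref{linear}. Choose $\kappa>0$ with $\varsigma=\kappa+2/\sigma<1$, and set
$$\|f\|_Y=\|f\|_{L^\sigma}+\ep^{\varsigma}\|f\|_{C^\kappa},\qquad \|Z\|_X=\|Z\|_{W^{2,\sigma}}+\ep^{\varsigma}\|Z\|_{C^{2,\kappa}}.$$
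Since $\|f\|_{L^\infty}\le C\ep^{-2/\sigma}\|f\|_Y$, multiplication by a bounded function with gradient $O(1/\ep)$ is uniformly bounded on $Y$. As $1$ is not an eigenvalue, Lemma \ref{linear} gives a uniform $W^{2,\sigma}$ bound for the inverse of $\F'(\overline W)$. Schauder estimates, in discs of radius $\ep$ in the interior and of fixed radius near $\partial D$, turn it into a uniform bound from $Y$ to $X$. Boundary data are handled by extension.

The derivatives of $\F$ with respect to $(W,\nabla W,D^2W)$ are bounded and have $q$-gradient $O(1/\ep)$. Therefore, in a ball $\|Z\|_X\le C\ep$, the derivative of \eqref{fixed} differs by $O(\ep^{1-\varsigma})$ from the linear problem just inverted. Since $\|\F(\overline W)\|_Y\le C\ep$, the contraction principle gives a unique solution in such a ball. Moreover, the distance in $X$ from any element of the ball to the solution is at most a constant times its error in \eqref{fixed}.

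Uniqueness gives the symmetry. Elliptic regularity and the analytic implicit function theorem give smoothness and analyticity in $\delta$. Since $Z\to0$ in $C^{2,\kappa}$, Schauder estimates give $Z=O(\ep)$ in every $C^i$ away from the origin. Hence $\Lambda=1+O(\ep^3)$. Dividing \eqref{fixed} by $\ep$ and passing to the limit we obtain (1).

\medskip
{\bf Step 3.} \emph{Proof of} (2). The function $W^\Theta=W\circ\Theta$ solves the problem with rotated vectors $v_i$. Let $\widetilde V=V-V\circ\Theta$. Since $T-T^{(1)}$ is invariant under $\Theta$,
$$\F(W^\Theta)=-\ep(L+1)\widetilde V+O(\ep^2)\quad\text{in }Y.$$
The coefficients of $\F'(W^\Theta)-(L+1)$ are $O(\ep)$ in $Y$, except for terms of size $(1+t/\ep)^{-1-\delta}$ in those of order zero and two. These multiply $\widetilde V$ and $D^2\widetilde V$, which are $O(t)$, so the products are $O(\ep)$ with bounded gradient. Hence $W^\Theta+\ep\widetilde V$ solves \eqref{fixed} up to $O(\ep^2)$, and $\|Z_\ep\|_X\le C$ by Step 2.

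Finally, subtract the equations of $W$ and $W^\Theta$ away from the origin and divide by $\ep^2$. A limit $Z_0\in\HH$ of $Z_\ep$ satisfies $(L+1)Z_0=f$, where $f$ is a sum of terms that are quadratic in $T$, $W_1$ and their rotations, or linear in $\sum\mu_iv_i^{\otimes4}$ and its rotation. So $f$, and therefore $Z_0$, has only modes $|j|\le6$.
\end{proof}

The function $U=W-q\cdot\nabla W$ decreases strictly along rays, so it is positive inside its domain, and $G>0$ everywhere. Extending $\ep\rho U$ by zero and normalizing, we obtain a homogeneous solution $u^\delta$ of \eqref{fbp}. Its free boundary is smooth outside the origin, and its gradient does not vanish in $\overline{\{u^\delta>0\}}\setminus\{0\}$.

\section{The linearized problem}

Let $\mathcal J$ be the linearization at $u=u^\delta$ of $\delta\Delta u+(1-\delta)D^2u(\nabla u,\nabla u)/|\nabla u|^2$ in $\R^N$. The \emph{Jacobi fields} of $u$ are the solutions of
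\begin{equation}\label{jacobi}
\mathcal J\varphi=0\ \text{ in }\{u>0\},\qquad
\nabla u\cdot\nabla\varphi=\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2}\,\varphi\ \text{ on }\partial\{u>0\}\setminus\{0\}.
\end{equation}
We take $\varphi=\ep\rho^{1+\lambda}\phi(q)\,Y_k(y^1/s_1)$, where $\lambda\in\mathbb C$ and $Y_k$ is a spherical harmonic of degree $k$ on $S^{n_1}$. The variation of $U$ at fixed $x$ equals the variation of $W$ at fixed $q$. So the product rule gives $\ep\rho^{1-\lambda}\mathcal J\varphi=(A_{k,\lambda}\phi)\,Y_k$, with
\begin{align*}
A_{k,\lambda}\phi={}&\F'(W)\phi-\frac{k(k+n_1-1)}{n_1(1+\ep\,v_1\cdot x)^2}\,\phi+\lambda\,b_W\phi
-2\lambda\ep^2\Big(\delta x+(1-\delta)\frac WG\zeta\Big)\cdot H\nabla\phi\\
&+\lambda\ep^2\Big[(1+\lambda)\Big(\delta+(1-\delta)\frac{\ep^2W^2}G\Big)+\frac{2(1-\delta)}G\Big(\frac WG\zeta-x\Big)\cdot H\zeta\Big]\phi .
\end{align*}
Subscripts on $b$ denote partial derivatives. On the boundary, $H\zeta=\frac12\nabla_xG$ is parallel to $q$, and the condition in \eqref{jacobi} becomes
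$$q\cdot\nabla\phi=\Big(1+\ep^2(1+\lambda)\frac{WG}{\zeta\cdot H\zeta}\Big)\phi.$$
After the identification with $D$ it reads $q\cdot\nabla\phi=(1+\ep^2g(\theta))\phi$, with $g$ constant up to $O(\ep)$ in every $C^i$. We conjugate by $\exp(\ep^2\chi_1g\log t)$, so that the domain becomes $\HH$, and keep the name $A_{k,\lambda}$. For bounded $k$ and $\lambda$ we then have
\begin{equation}\label{A}
A_{k,\lambda}=HaH:D^2+b_x\cdot\nabla+1+\lambda-\frac k{(1+\ep\,v_1\cdot x)^2}+\ep^2S+O(\ep^3).
\end{equation}
Here $S$ is a first order operator, given by a rotation invariant expression in $(q,W,x,H)$, with
$$|S\phi|\le C\big((t+\ep)^{-2}|\phi|+(t+\ep)^{-1}|\nabla\phi|\big).$$
The operator $A_{k,\lambda}$ is holomorphic in $\lambda$ and real for real $\lambda$. Apart from the real potential containing $v_1\cdot x$, it commutes with the reflection.

Let $A^0=L+1+\lambda-k$. By Proposition \ref{cone}(1), the coefficients of $(A_{k,\lambda}-A^0)/\ep$ are bounded in $L^2(D)$ and converge weakly to those of
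\begin{equation}\label{A1}
A^1_k\phi=-2\tr\big(H_0a_0H_0\,D^2W_1\,H_0\,D^2\phi\big)-2rt\,T(\nu,\nu,\nabla\phi)+2kr\,(v_1\cdot\nu)\,\phi .
\end{equation}
Here $H_0=(D^2W_0)^{-1}$. In the frame $(\nu,\nu^\perp)$, $H_0=\operatorname{diag}(t',t/r)$ and $a_0=\operatorname{diag}(1,\delta)$.

We shall use the following reduction. Suppose that $\gamma_j$ is close to $1-k$, and let $\Pi$ be the $\langle\cdot,\cdot\rangle$-orthogonal projection onto its eigenspace $E$. Let $\lambda$ lie in a small fixed disc centered at $0$. By Lemma \ref{linear}, every $\phi^\circ\in E$ has a unique \emph{lift} $\phi\in\HH$ with $\Pi\phi=\phi^\circ$ and $(1-\Pi)A_{k,\lambda}\phi=0$. The lifts converge to $\phi^\circ$ in $W^{2,2}$. The \emph{reduced matrix}
$$M(\lambda)\phi^\circ=\Pi A_{k,\lambda}\phi$$
is holomorphic in $\lambda$, converges uniformly to $(1+\lambda-k-\gamma_j)I$, and has a kernel isomorphic to that of $A_{k,\lambda}$. We write $\RR$ for the inverse of $A^0$ on $\ker\Pi$, extended by zero on $E$.

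The next result is the central one. We take $k=1$ and $j=\ell$, shrinking $\mathcal I$ if necessary.

\begin{prop}\label{complex}
Let $h\to h_0\ne1/\sqrt2$. For large $n$ and every $\delta\in\mathcal I$, the zeros of $\det M$ are $\lambda(\delta)$ and $\overline{\lambda(\delta)}$, where $\im\lambda(\delta)>0$. They are simple, they depend analytically on $\delta$, and $\lambda(\delta)\to\gamma_\ell(\delta)$ uniformly.
\end{prop}

\begin{proof}
By Rouch\'e's theorem, $\det M$ has two zeros counted with multiplicity, and they tend to $\gamma_\ell$. The set of zeros is invariant under conjugation. So it suffices to prove that $\det M(\lambda)\ne0$ for small $\ep$, along any sequence with $\lambda$ real and $\lambda-\gamma_\ell\to0$. We write $A=A_{1,\lambda}$.

\medskip
{\bf Step 1.} \emph{Symmetrization.} Let $A^s$ be the average of the conjugates of $A$ by the group generated by $\Theta$ and the reflection. Lemma \ref{linear} applies to $A^s$ as well. Since $3\nmid\ell$, the group acts irreducibly on $E$. Hence the reduced matrix $M^s$ of $A^s$ is a real multiple of the identity.

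Let $P$ be the part of $A^1_1$ of modes $\pm1$, that is, \eqref{A1} with $V$ and $T^{(1)}$ in place of $W_1$ and $T$. Its coefficients are bounded, those of second order are $O(r)$, and $A^1_1-P$ has modes $\pm3$. We claim that
\begin{equation}\label{split}
A-A^s=\ep P+\ep^2P_\ep,
\end{equation}
where the coefficients of $P_\ep$ are $O(1)$ in $L^2$ and $O(1/\ep)$ in $L^\infty$, and every weak limit $P_0$ of $P_\ep$ has only modes $0<|j|\le6$.

Indeed, up to $O(\ep^3)$, each coefficient in \eqref{A} is the sum of a rotation invariant expression $c[W]$ in $(q,W,\nabla W,D^2W)$ and of $\ep$ times a smooth function of $(q,x,\ep)$. The derivatives of $c$ with respect to $(W,\nabla W,D^2W)$ are bounded, and differ from their limits by $O(\ep)$ in $L^2$. We use Proposition \ref{cone}(2) to expand $c[W]-c[W\circ\Theta]$, and Proposition \ref{cone}(1) to expand the second summand. This gives \eqref{split}, the bounds, and the restriction $|j|\le6$. Mode $0$ is absent because $A$ commutes with the reflection up to a potential, so that $A$ and $A^s$ have the same average over all rotations.

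\medskip
{\bf Step 2.} \emph{Expansion of $M-M^s$.} Let $\phi$ and $\phi^s$ be the lifts of $\phi^\circ$ for $A$ and $A^s$, and let $\psi_\ep=(\phi-\phi^s)/\ep$. Then $(1-\Pi)A\psi_\ep=-(1-\Pi)(P+\ep P_\ep)\phi^s$, so $\psi_\ep\to-\RR P\phi^\circ$ strongly in $W^{2,2}$. We also have $\Pi P\phi^\circ=0$, $\Pi A^0\psi_\ep=0$ and $\phi^s-\phi^\circ=-\RR(A^s-A^0)\phi^s$. Therefore
\begin{equation}\label{three}
\frac{M-M^s}{\ep^2}\,\phi^\circ=-\Pi P\RR\,\frac{A^s-A^0}\ep\,\phi^s+\Pi P_\ep\phi^s+\Pi\,\frac{A-A^0}\ep\,\psi_\ep .
\end{equation}

The maps $\Pi$ and $\Pi P\RR$ are given by integration against bounded functions. For $\Pi$ this holds because $\phi_\ell\,r^{\delta-1}$ is bounded. For $\Pi P\RR$, integration by parts gives $\langle P\RR f,\phi_\ell e^{i\ell\theta}\rangle=\langle f,g\rangle$, where $g$ has modes $\ell\pm1$ and solves $A^0g=O(r^{\alpha_\ell-1})$ with an inhomogeneous boundary condition. Since $\alpha_{\ell\pm1}>1$, variation of constants gives $g=O(r)$.

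Thus each term in \eqref{three} is the integral of a product of three factors: a bounded function, a coefficient that converges weakly in $L^2$ along a subsequence, and a derivative that converges strongly in $L^2$. We may pass to the limit. Since $2\ell>6$, only operators of total mode $0$ contribute, and
\begin{equation}\label{second}
M=M^s-\ep^2\,\Pi P\RR P+o(\ep^2),
\end{equation}
where $\Pi P\RR P$ is diagonal in the basis $\phi_\ell e^{\pm i\ell\theta}$. As $A$ is real, $\det M=|M_{11}|^2-|M_{12}|^2$ in this basis. By \eqref{second}, $\det M>0$ for small $\ep$ provided that
\begin{equation}\label{goal}
\im\langle P\RR P\phi^\circ,\phi^\circ\rangle\ne0\qquad\text{for }\phi^\circ=\phi_\ell e^{i\ell\theta},\ \lambda=\gamma_\ell .
\end{equation}

\medskip
{\bf Step 3.} \emph{The nonsymmetric part of $P$.} In this step gradients are taken in $x$, and expansions in $\eta$ hold away from $q=0$. For small $\eta$, let $U=U_0+\eta V+O(\eta^2)$ be the function whose Legendre transform is $W_0+\eta V$. Up to $O(\eta^2)$ it solves
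$$\frac\delta{\mathsf m}\dv(\mathsf m\nabla U)+U=0,\qquad
\mathsf m=|\nabla U|^{p-2}\exp\Big((p-1)\big(-|x|^2+\tfrac\eta3T^{(1)}(x,x,x)\big)\Big).$$
The linearization of this equation is
\begin{equation}\label{lin}
\frac1{\mathsf m}\dv(\mathsf m\,a_0\nabla\phi)+(p-2)\frac{U}{|\nabla U|^2}\nabla U\cdot\nabla\phi+\phi ,
\end{equation}
with $a_0$ evaluated at $\nu=q/|q|$. In the variable $q$ it equals $L+1+\eta(P-2r\,v_1\cdot\nu)+O(\eta^2)$.

To first order, $U=U_0(\tilde r)$ with $\tilde r=r-\eta T_1\xi\cos\theta$. Hence $|\nabla U|^{-2}=t(\tilde r)^{-2}(1+2\eta T_1\xi'\cos\theta)$. Define $\Xi$ by $\Xi'(U_0)=(p-2)U_0/t^2$. Since $a_0\nabla U=\nabla U$, the operator \eqref{lin} equals, up to $O(\eta^2)$,
$$\frac1{\mathsf me^{\Xi(U)}}\dv\big(\mathsf me^{\Xi(U)}a_0\nabla\phi\big)+\phi+\eta\,\mathcal N\phi,\qquad
\mathcal N=-2(p-2)T_1\frac{U_0\,\xi'}{t}\cos\theta\;\partial_r .$$
On the boundary $U=0$ and $|\nabla U|=1$, so the condition defining $\HH$ is a conormal Robin condition. Thus the first term is symmetric for the measure $\mathsf me^{\Xi(U)}dx$. Transported to $D$, this measure is a constant multiple of $(1+\eta\varkappa+O(\eta^2))\,w\,dr\,d\theta$. The real function $\varkappa$ is bounded, because at fixed $q$ the first variation of $U$ is $V-t\partial_tV=O(t^3)$. Differentiating the symmetry relation at $\eta=0$, we find that
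\begin{equation}\label{sym}
P-\mathcal N+\varkappa\,(L+\gamma_\ell)\quad\text{is symmetric for }\langle\cdot,\cdot\rangle .
\end{equation}
This holds on functions of $\HH$ that vanish near the origin. By approximation it holds on the functions used below, which vanish there to an order greater than one.

\medskip
{\bf Step 4.} \emph{Proof of \eqref{goal}.} Write $P=P^e+Q$, where $Q=2\sqrt{1+h^2}\,r\sin\theta$ and $P^e$ commutes with the reflection. The real operators $P^e\RR P^e$ and $Q\RR Q$ commute with the reflection, so they contribute real numbers to \eqref{goal}. The remaining terms are $\langle P^e\psi,\phi^\circ\rangle+\langle P^e\phi^\circ,\psi\rangle$, where, by \eqref{xiz},
$$\psi=\RR Q\phi^\circ=-i\sqrt{1+h^2}\,\big(z_+e^{i\theta}-z_-e^{-i\theta}\big)\phi^\circ .$$
Property \eqref{sym} also holds for $P^e$. The symmetric part contributes a real number. So does $\varkappa(L+\gamma_\ell)$, whose contribution is $\langle\varkappa Q\phi^\circ,\phi^\circ\rangle$. Hence
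\begin{align*}
\im\langle P\RR P\phi^\circ,\phi^\circ\rangle&=\im\big(\langle\mathcal N\psi,\phi^\circ\rangle+\langle\mathcal N\phi^\circ,\psi\rangle\big)\\
&=2\pi(p-2)\,T_1\sqrt{1+h^2}\int_0^R\frac{U_0}{t}\,\xi'\,(z_+'-z_-')\,\phi_\ell^2\,w\,dr .
\end{align*}
The integrand is negative by Lemma \ref{signs}, and $T_1\ne0$ by \eqref{T}.
\end{proof}

For $k=2$ and $\lambda=0$ the limit operator $L-1$ is never invertible: its kernel consists of the linear functions of $q$. We now show that this degeneracy disappears at order $\ep^2$.

\begin{prop}\label{hyper}
If $\ell$ is large, there is $h_0\ne1/\sqrt2$ with the following property. If $h\to h_0$, $\delta\to\delta_\ell$ and $\lambda\to0$ with $\lambda\in i\R$, then $A_{2,\lambda}$ is invertible for large $n$.
\end{prop}

\begin{proof}
{\bf Step 1.} \emph{The limit $\ep\to0$.} We use the reduction with $k=2$ and $j=1$. For functions $g$ of $\theta$, define
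$$\mathcal Kg=\big(2v_1\cdot\nu-T(\theta)\big)g-\tfrac13\,\partial_\theta T\,\partial_\theta g .$$
Let $\phi^\circ=tg_1(\theta)$ be linear. Then $A^1_2\phi^\circ=2rt\,\mathcal Kg_1$ has modes $0$ and $\pm2$. By \eqref{A},
$$A_{2,0}\phi^\circ=\ep A^1_2\phi^\circ+\ep^2f_\ep,\qquad |f_\ep|\le C/(t+\ep).$$
The functions $f_\ep$ converge pointwise to a function $f_0$ with $|f_0|\le C/t$. This last constant depends only on $h$, on $\|W_1\|_{C^1}$ and on bounds for $W_0$.

If $\phi$ is the lift of $\phi^\circ$, then $(\phi-\phi^\circ)/\ep\to\psi=-\RR A^1_2\phi^\circ$ strongly in $W^{2,2}$. The projection $\Pi$ is again given by integration against bounded functions. As in \eqref{three}, we obtain
$$\ep^{-2}M(0)\phi^\circ\to\mathsf M\phi^\circ:=\Pi f_0+\Pi A^1_2\psi .$$
By Cauchy's estimates, $M(\lambda)=\lambda(I+o(1))+\ep^2(\mathsf M+o(1))$. So it suffices to choose $h_0$ in such a way that $\mathsf M$ has no eigenvalue on $i\R$. Since $\mathsf M$ is a real operator in dimension two, this holds if its trace and its determinant are both nonzero.

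\medskip
{\bf Step 2.} \emph{The behavior of $\mathsf M$ as $\delta=\delta_\ell\to0$.} Below, $e$ denotes even power series in $r$ that are analytic in $\delta$ at $\delta=0$. By the method of Frobenius,
$$W_1-V=T_3\,t\,\big(r^{\alpha_3-1}e+r^4e\big)\cos3\theta,\qquad \xi=e .$$
No small denominator appears, because for $\delta=0$ the odd solution of $\phi''-2r\phi'+\phi=0$ does not satisfy the boundary condition. Indeed, it is positive by the proof of Lemma \ref{spec}, while the first odd eigenvalue is $-1$. In particular $\|W_1\|_{C^1}\le C$ and $\Pi f_0=O(1)$.

The radial part of $\psi$ is of the form $e$. Indeed, for $\delta=0$ the odd solution $t$ of $\phi''-2r\phi'-\phi=0$ satisfies the boundary condition, so the even one does not.

The rest of $\psi$ is $t\,z(r)\,g_2(\theta)$, where $g_2$ is the part of $\mathcal Kg_1$ of modes $\pm2$. With $\varpi=t^2w$,
$$(\varpi z')'-3\delta\,\varpi z/r^2=-2r\varpi,\qquad z'(R)=0 .$$
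Thus $z=r^3e+c_\delta z^0$, where $z^0=r^{\alpha_2-1}(1+\delta r^2e)$ and $\alpha_2-1=O(\delta)$. Integrating the equation we see that $\delta c_\delta$ has a positive limit $c$. Since $|D^2W_1|\le C/r$, functions bounded in $C^2$ contribute $O(1)$ to $\mathsf M$. Therefore
$$\delta\,\mathsf M\phi^\circ=(c+o(1))\,\Pi A^1_2(tz^0g_2)+O(\delta).$$

The last two terms of \eqref{A1}, applied to $tz^0g_2$, converge boundedly to $2rt\,\mathcal Kg_2$. For the first term we use the frame $(\nu,\nu^\perp)$. The $(2,2)$ entry of $D^2(tz^0g_2)$ is $O(r^{\alpha_2-2})$, and the other entries are $O(\delta r^{\alpha_2-2})$. Since $a_0=\operatorname{diag}(1,\delta)$, the first term is bounded by $C\delta r^{\alpha_2-2}|D^2W_1|$. Hence $V$ contributes $O(\delta)$, and $W_1-V$ contributes at most
$$C\delta\int_0^Rr^{\alpha_2+\alpha_3-3+\delta}\,dr\le C .$$
This last contribution sends $e^{\mp2i\theta}$ to $T_3e^{\pm i\theta}$ times a real number that does not depend on $h$.

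\medskip
{\bf Step 3.} \emph{Choice of $h_0$.} Let $v=h-i\sqrt{1+h^2}$. A direct computation gives
\begin{align*}
\mathcal Ke^{ij\theta}={}&\Big(v-\frac{3-j}6T_1\Big)e^{i(j+1)\theta}+\Big(\bar v-\frac{3+j}6T_1\Big)e^{i(j-1)\theta}\\
&-\frac{1-j}2T_3\,e^{i(j+3)\theta}-\frac{1+j}2T_3\,e^{i(j-3)\theta}.
\end{align*}
So, in the basis $te^{\pm i\theta}$, we have $\delta\,\mathsf M=c'\mathsf M_0+o(1)$ with $c'>0$ and
$$\mathsf M_0=\begin{pmatrix}\bar{\mathsf b}&dT_3\\ dT_3&\mathsf b\end{pmatrix}
\begin{pmatrix}\mathsf a&-T_3\\-T_3&\bar{\mathsf a}\end{pmatrix},\qquad
\mathsf a=v-\frac{T_1}3,\quad \mathsf b=v-\frac{5T_1}6 .$$
Here $d=d(\delta)$ is real, bounded and independent of $h$. By \eqref{T}, $\re\mathsf a=-T_3$, and so
$$\det\mathsf M_0=(1+h^2)\big(|\mathsf b|^2-d^2T_3^2\big),\qquad \tr\mathsf M_0=2\big(\re(\mathsf a\bar{\mathsf b})-dT_3^2\big).$$
As $h$ goes from $0$ to $\infty$, the rational function $|\mathsf b|^2/T_3^2$ goes from $25/4$ to $17/4$, and $\re(\mathsf a\bar{\mathsf b})/T_3^2$ goes from $5/2$ to $7/2$. So we can fix three values of $h$, different from $1/\sqrt2$, at which each of these functions takes three different values. Whatever $d$ is, at one of these three values both the trace and the determinant are bounded away from zero by a fixed constant. For large $\ell$ we take this value as $h_0$.
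\end{proof}

\section{A criterion for minimality}

Our cones have curvature of order $\sqrt N/|y|$. We show that any solution with curvature much smaller than $N/|y|$ is a minimizer. Homogeneity is not required.

\begin{prop}\label{crit}
For $p>2$ there is $\eta_0>0$, locally uniform in $p$, with the following property. Let $u\ge0$ be a Lipschitz classical solution of \eqref{fbp} in $\R^N\setminus\{0\}$, with smooth free boundary, and let $\Omega=\{u>0\}$. Assume that $\nabla u\ne0$ in $\Omega$ and that, for some $1\le\Lambda\le\eta_0N$,
\begin{enumerate}
\item $|\nabla u|^{p-2}\nabla u$ extends from $\Omega$ to a locally Lipschitz field $X$ in $\R^N\setminus\{0\}$ with $|X|\le1$ and $|\dv X|\le\Lambda/|y|$;
\item $1-|\nabla u|^p\le\Lambda u/|y|$ and $\big|y\cdot\nabla|\nabla u|^{p-2}\big|\le|\nabla u|^{p-2}$ in $\Omega$.
\end{enumerate}
Then, for every ball $B$ and every nonnegative $v\in u+W^{1,p}_0(B)$,
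$$J_p(v;B)-J_p(u;B)\ge\Lambda^p\int_B\frac{|v-u|^p}{|y|^p}\,dy .$$
\end{prop}

\begin{proof}
Let $f=v-u$ and $g=\Lambda f/|y|$. Let $F=|\nabla u|^{p-2}$ in $\Omega$ and $F=1$ outside, so that $F$ is locally Lipschitz and $|X|\le F\le1$. For a large constant $K=K(p)$, consider the field
$$Y=-pfX+pfgX+\frac KN\big(Fg^2+|g|^p\big)\,y .$$
We take $\eta_0$ so small that $N\ge3p$ and $Kp\eta_0\le1/2$. By Hardy's inequality $|Y|/|y|$ is integrable, and so $\int_B\dv Y=0$. Hence $J_p(v;B)-J_p(u;B)=\int_B\mathcal E$, where $\mathcal E$ is the difference of the two integrands plus $\dv Y$. Using (1), (2) and $\dv X=0$ in $\Omega$, we get
\begin{equation}\label{calib}
\begin{aligned}
\mathcal E\ge{}&\mathcal B-p|g|\chi_{\{u=0\}}+2p\,g\,X\cdot\nabla f\\
&+\Big(\frac K2-2p\Big)\big(Fg^2+|g|^p\big)-\frac12\big(F|g|+|g|^{p-1}\big)|\nabla f|,
\end{aligned}
\end{equation}
where
$$\mathcal B=|\nabla v|^p-|\nabla u|^p-pX\cdot\nabla f+(p-1)\big(\chi_{\{v>0\}}-\chi_{\{u>0\}}\big).$$
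We show that $\mathcal E\ge|g|^p$ almost everywhere if $K$ is large. This is trivial where $u=v=0$. We shall use that $\frac12(|g|+|g|^{p-1})\le|g|+|g|^p$.

Where $u>0$ and $v>0$, we have $\mathcal B\ge c(p)\big(F|\nabla f|^2+|\nabla f|^p\big)$. The claim follows from Young's inequality.

Where $u>0=v$, we have $\nabla f=-\nabla u$ and, by (2),
$$\mathcal B=-(p-1)(1-|\nabla u|^p)\ge-(p-1)|g|,\qquad 2p\,g\,X\cdot\nabla f=2p|g||\nabla u|^p .$$
If $|\nabla u|^p\ge1/2$, these two terms add up to at least $|g|$, which is enough. Otherwise $|g|\ge1/2$ by (2), and the term containing $K$ dominates all the others.

Where $u=0<v$, we have $\mathcal B=|\nabla v|^p+p-1-pX\cdot\nabla v$. Since $|X|\le1$ and $s^p+p-1\ge\frac p2(s^2+1)$,
$$\mathcal B\ge\frac p2\,(1-X\cdot\nabla v)^2,\qquad \mathcal B\ge c(p)\Big(\big||\nabla v|-1\big|^2+\big||\nabla v|-1\big|^p\Big).$$
The second and third terms in \eqref{calib} add up to $pg-2pg\,(1-X\cdot\nabla v)$. In the last term we use $|\nabla f|\le1+\big||\nabla v|-1\big|$. The claim follows again from Young's inequality.
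\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal P$ be the set of the numbers $1+1/\delta_\ell$, with $\ell$ as in Lemma \ref{choice} and so large that Proposition \ref{hyper} holds. Fix such an $\ell$ and the corresponding $h_0$. For large $N$, let $n_1=n_2=\lfloor n/(2+2h_0^2)\rfloor$, so that $h\to h_0$.

By Proposition \ref{complex}, the analytic function $\re\lambda(\delta)$ has opposite signs at the ends of $\mathcal I$. So it changes sign at an isolated zero $\delta_*$. We write $\lambda(\delta_*)=i\omega_*$, where $\omega_*>0$. As $N\to\infty$, $\delta_*\to\delta_\ell$ and $\omega_*\to0$. We fix $N$ large, and set $u_*=u^{\delta_*}$ and $\Sigma=\{u_*>0\}\cap S^{N-1}$.

\medskip
{\bf Step 1.} \emph{An equation on $\Sigma$.} Let $\Psi\in C^{2,\kappa}(\overline\Sigma)$ be small and invariant under $O(n_1-1)\times O(n_2+1)\times O(n_3+1)$, where the first factor fixes the plane of the rotations $\OO_\vartheta$. For $\omega$ near $\omega_*$, define on $\overline{\{u_*>0\}}\setminus\{0\}$
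$$\psi(y)=|y|\,\Psi\big(\OO_{\omega\log|y|}\,y/|y|\big),\qquad \Phi(y)=y-\psi(y)\frac{\nabla u_*(y)}{|\nabla u_*(y)|^2}.$$
The map $\Phi$ commutes with the spiral motions $y\mapsto\tau\OO_{-\omega\log\tau}y$. We extend it to a diffeomorphism of $\R^N\setminus\{0\}$ with the same property, $C^2$-close to the identity near the unit sphere. Then $u=u_*\circ\Phi^{-1}$ satisfies $u_\tau=u\circ\OO_{\omega\log\tau}$. Moreover $u$ determines $\Psi$, since where it is positive it is strictly increasing in the direction of $\nabla u_*$.

We pull back the two equations in \eqref{fbp} by $\Phi$ and restrict them to $\Sigma$. Then \eqref{fbp} becomes an equation
$$\mathcal G(\delta,\omega,\Psi)=0\qquad\text{in }C^\kappa(\overline\Sigma)\times C^{1,\kappa}(\partial\Sigma),$$
where $\mathcal G$ is smooth and commutes with the rotations $\OO_\vartheta$. The cones $u^\delta$ give solutions $\Psi_\delta$ for every $\omega$, with $\Psi_{\delta_*}=0$. The derivative of $\mathcal G$ at $\Psi_\delta$ is equivalent to problem \eqref{jacobi} for $u^\delta$, restricted to functions with the spiral symmetry. The spiral motions are transverse to the sphere and preserve the free boundary of the cone. So this is an oblique derivative problem for a scalar elliptic equation on $\Sigma$, and it is Fredholm of index zero.

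\medskip
{\bf Step 2.} \emph{The kernel at $(\delta_*,\omega_*,0)$.} We expand in $O(n_1-1)$-invariant spherical harmonics on $S^{n_1}$. There is exactly one, $Y_{k,m}$, of degree $k$ with $Y_{k,m}\circ\OO_\vartheta=e^{im\vartheta}Y_{k,m}$, for each $|m|\le k$ with $m\equiv k \pmod 2$. The corresponding component of a Jacobi field is an element of the kernel of $A_{k,im\omega_*}$.

If $k=0$, then $m=0$, and $A_{0,0}$ is invertible because $1$ is not an eigenvalue.

If $k=1$, then $m=\pm1$. By Proposition \ref{complex} each of the two kernels has dimension one.

If $k=2$, there is no kernel by Proposition \ref{hyper}.

If $k=3$, then $m\neq0$. By Lemma \ref{spec}, $L-2$ is invertible unless $\gamma_0=-2$. In that case the reduced matrix is a scalar with exactly one zero near $0$, which must be real. So there is no kernel for $\lambda=im\omega_*$.

Finally, let $k\ge4$. Since $\gamma_0>-3$, the solution in $\HH$ of $(L-3)\phi=-1$ is positive in $\overline D$. By Lemma \ref{linear}, so is the solution $\hat\phi$ of $A_{4,0}\hat\phi=-1$. As a function of $s$, $\rho\hat\phi$ satisfies the boundary condition and is a strict supersolution of the equation for every $k\ge4$. If $A_{k,im\omega_*}\phi=0$, the real and imaginary parts of $\rho^{1+im\omega_*}\phi/(\rho\hat\phi)$ are periodic in $\log\rho$, so they attain their extrema. They vanish by the maximum principle and Hopf's lemma.

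Thus the real kernel and cokernel have dimension two, and lie in the components $k=1$, $m=\pm1$. We identify both with $\mathbb C$.

\medskip
{\bf Step 3.} \emph{Bifurcation.} The Lyapunov--Schmidt reduction for $\Psi-\Psi_\delta$ turns $\mathcal G=0$ into a smooth equation $\mathsf f(\delta,\omega,z)=0$, where $z$ and $\mathsf f$ are complex and $\mathsf f(\delta,\omega,0)=0$. The derivative of $\mathsf f$ at $z=0$ is multiplication by $\mathsf g(\delta,i\omega)$, where $\mathsf g(\delta,\lambda)$ is a scalar reduction of the holomorphic family $A_{1,\lambda}$. The zero $\lambda(\delta)$ is simple, so
$$\mathsf g(\delta,i\omega)=\big(i\omega-\lambda(\delta)\big)\,\mathsf e(\delta,\omega)$$
with $\mathsf e$ continuous and nonzero. Since $\re\lambda$ changes sign at $\delta_*$, this function has winding number $\pm1$ on the boundary of arbitrarily small rectangles around $(\delta_*,\omega_*)$. For real $z\to0$, $\mathsf f/z\to\mathsf g$ uniformly. Hence, for every small real $z\ne0$, there is a solution $(\delta,\omega,\Psi)$, and it can be chosen to tend to $(\delta_*,\omega_*,0)$ as $z\to0$.

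The corresponding $u$ satisfies (1), by elliptic regularity. If $u\circ\OO_\vartheta=u$, then $\Psi\circ\OO_\vartheta=\Psi$, so $e^{i\vartheta}z=z$ and $\vartheta\in2\pi\mathbb Z$. This proves (3).

\medskip
{\bf Step 4.} \emph{Minimality.} We check the hypotheses of Proposition \ref{crit} with $\Lambda=C\sqrt N$. In this step $C$ depends only on $\ell$ and $h_0$.

The function $|\nabla u|^2$ attains its maximum, by the spiral symmetry, and is a subsolution of the linearized $p$-Laplace equation. Thus $|\nabla u|\le1$.

For the cone, $|\nabla u_*|$ is homogeneous of degree zero and uniformly Lipschitz in $x$, while $U$ is comparable to the distance to $\partial\{U>0\}$. Hence $1-|\nabla u_*|^p\le CU\le C\sqrt N\,u_*/|y|$. As $z\to0$, we have $|\nabla u|\circ\Phi\to|\nabla u_*|$ in $C^1$ near $\overline\Sigma$, and both functions equal $1$ on the free boundary. So hypothesis (2) holds for small $z$.

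By Proposition \ref{cone}, we can extend $U$ from $\{U>0\}$ to a function $\widetilde U$ that is bounded in $C^2(\R^2)$ and supported in a fixed disc. Let $\tilde u_*$ be the corresponding homogeneous extension of $u_*$. The computation that led to \eqref{F} shows that $|\Delta\tilde u_*|$ and the operator norm of $D^2\tilde u_*$ are at most $C\sqrt N/|y|$. For small $z$, the same is true of $\tilde u=\tilde u_*\circ\Phi^{-1}$. Hypothesis (1) then holds with $X=\nabla\tilde u/\max(1,|\nabla\tilde u|)$ in $\{u=0\}$.

For large $N$ we have $C\sqrt N\le\eta_0N$. Replacing a competitor by its positive part lowers $J_p$ unless it is already nonnegative, so Proposition \ref{crit} gives assertion (2) of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nomono}]
The function $\mathcal W(u_\tau)$ would be monotone and periodic in $\log\tau$, and therefore constant. But $u$ is not homogeneous.
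\end{proof}

\begin{proof}[Proof of Corollary \ref{combustion}]
Let $u^\eta$ minimize $\int_B\big(|\nabla v|^p+p\int_0^v\beta_\eta\big)\,dy$ in $u+W^{1,p}_0(B)$. Then $0\le u^\eta\le\max_{\overline B}u$ and $\Delta_pu^\eta=\beta_\eta(u^\eta)$. Comparison with $u$ shows that the minimum is at most $J_p(u;B)$. By lower semicontinuity and Fatou's lemma, every weak limit $v$ of $u^\eta$ satisfies $J_p(v;B)\le J_p(u;B)$. So $v=u$ by Theorem \ref{main}(2). The convergence is locally uniform, because uniformly bounded nonnegative solutions are locally uniformly Lipschitz \cite[Corollary 3.1]{MW2}.
\end{proof}

\appendix
\section{A result on linear equations in the plane}

The following lemma rests on the Cordes condition, which every uniformly elliptic operator in the plane satisfies; see \cite{C}.

\begin{lema}\label{linear}
Let $A_i$ be second order operators in $D$ with uniformly bounded measurable coefficients. Assume that their principal parts are real, uniformly elliptic, and equicontinuous near $\partial D$, and that their coefficients converge in measure to those of $L+\gamma$, $\gamma\in\mathbb C$. Let $\Pi$ be zero or the $\langle\cdot,\cdot\rangle$-orthogonal projection onto an eigenspace of $L$, and assume that its range contains $\ker(L+\gamma)$.

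Then $A_i:\HH\to L^2(D)$ is Fredholm of index zero. For large $i$, $(1-\Pi)A_i$ is an isomorphism of $\HH\cap\ker\Pi$ onto $L^2(D)\cap\ker\Pi$, and the inverses are uniformly bounded and converge strongly. Moreover, there is $\sigma>2$, depending only on the ellipticity, such that if $\Pi=0$ the inverses are uniformly bounded from $L^\sigma$ to $W^{2,\sigma}$.
\end{lema}

\begin{proof}
If $a$ is a positive symmetric $2\times2$ matrix, then, in the Hilbert--Schmidt norm,
$$\Big|\Delta\phi-\frac{\tr a}{|a|^2}\,a:D^2\phi\Big|\le\Big(1-\frac{2\det a}{|a|^2}\Big)^{1/2}|D^2\phi| .$$
The norm of $D^2\Delta^{-1}$ in $L^\sigma(\R^2)$ tends to $1$ as $\sigma\to2$. This gives interior estimates for $\sigma\ge2$ close to $2$. Near $\partial D$ we use the $L^\sigma$ estimates for the oblique derivative problem with continuous coefficients. Together they give
\begin{equation}\label{apriori}
\|\phi\|_{W^{2,\sigma}}\le C\big(\|A_i\phi\|_{L^\sigma}+\|\phi\|_{L^\sigma}\big),\qquad\phi\in\HH\cap W^{2,\sigma}.
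\end{equation}
The same estimate holds along the segment joining $A_i$ to $\Delta$, so the index is zero.

Suppose that $\|\phi_i\|_{W^{2,2}}=1$, $\Pi\phi_i=0$ and $(1-\Pi)A_i\phi_i\to0$. Along a subsequence $\phi_i\rightharpoonup\phi$, and then $A_i\phi_i\rightharpoonup(L+\gamma)\phi$. Since $\Pi$ commutes with $L$, we get $\phi=0$. As $\Pi$ has finite rank, $A_i\phi_i\to0$ strongly, which contradicts \eqref{apriori}. This proves the uniform bound, and the argument in $L^\sigma$ is the same. Surjectivity follows from the index. The inverses converge strongly because the operators $A_i$ do.
\end{proof}

The proof is unchanged if $\Pi$ is replaced by projections that converge to it in norm. This is the case when $\delta$ varies along the sequence.

\end{document}
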